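\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[centering]{geometry}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=3em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sn}{\mathsf n}
\newcommand{\bw}{\mathbf w}
\newcommand{\bF}{\mathbf F}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
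\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Asymptotic stability of standing waves]{Asymptotic stability of standing waves for double-power nonlinear Schr\"odinger equations in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the long-time dynamics near standing waves of the nonlinear Schr\"odinger equation with a defocusing lower power and a focusing higher power in dimensions $d\ge3$. Fukaya and Hayashi defined a mass slope at zero frequency and showed that the stationary solution is unstable when this slope is negative. We prove that, when it is positive, every standing wave of small positive frequency is asymptotically stable in the energy space. Each nearby solution converges, modulo symmetries, to a solitary wave in $L^s$ for $2<s<2d/(d-2)$. No symmetry, spatial decay or spectral hypothesis is assumed. In each dimension the slope is positive on an open set of mass-subcritical exponents, which contains an explicit family of long-range nonlinearities. When the slope is negative, the same convergence holds for every solution that remains near the standing wave. The proof derives the required spectral properties from the zero-frequency limit and combines a resolvent estimate with virial and interaction Morawetz estimates.
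\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
We consider
\begin{equation}\label{eq}
i\pt_tu+\Delta u-g(u)=0,\qquad g(u)=|u|^{p-1}u-|u|^{q-1}u,\qquad (t,x)\in\R\times\R^d,
\end{equation}
where $d\ge3$ and $1<p<q<2^*-1$, with $2^*=2d/(d-2)$. The equation is locally well-posed in $H^1$, and globally so if $q<1+4/d$; see \cite{C03}. For every $\omega\ge0$, the problem
\begin{equation}\label{sp}
-\Delta\phi+\omega\phi+g(\phi)=0
\end{equation}
has exactly one positive radial solution $\phi_\omega$ tending to zero at infinity. Its decay is exponential if $\omega>0$ and algebraic if $\omega=0$. The symmetries of \eqref{eq} produce from $e^{i\omega t}\phi_\omega$ solitary waves with profiles
\[
\Psi[\omega,c,\gamma,y](x)=e^{i\gamma+ic\cdot(x-y)/2}\phi_\omega(x-y).
\]
The linearization at $\phi_\omega$ is described by
\[
L^\pm_\omega=-\Delta+\omega+V^\pm_\omega,\qquad
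V^+_\omega=p\phi_\omega^{p-1}-q\phi_\omega^{q-1},\qquad
V^-_\omega=\phi_\omega^{p-1}-\phi_\omega^{q-1}.
\]

\subsection{Stability and asymptotic stability}
Put $\dist_\omega(u)=\inf_{\gamma,y}\|u-\Psi[\omega,0,\gamma,y]\|_{H^1}$. The standing wave $e^{i\omega t}\phi_\omega$ is \emph{stable} if $\sup_t\dist_\omega(u(t))\to0$ as $\dist_\omega(u(0))\to0$. Let $M(\omega)=\frac12\|\phi_\omega\|_{L^2}^2$. By \cite{GSS87,GSS90,W86}, it is stable if $M'(\omega)>0$ and unstable if $M'(\omega)<0$. We are concerned with the following stronger property.

\begin{definition*}
A solution $u\in C([0,\infty),H^1)$ of \eqref{eq} \emph{relaxes to a solitary wave} if there are $\omega_+>0$, $c_+\in\R^d$ and $C^1$ functions $\gamma(t)$, $y(t)$ such that, as $t\to\infty$, we have $\dot y(t)\to c_+$ and
\[
\|u(t)-\Psi[\omega_+,c_+,\gamma(t),y(t)]\|_{L^s(\R^d)}\to0\qquad\text{for all }2<s<2^*.
\]
A standing wave is \emph{asymptotically stable} if it is stable and every solution with $\dist_\omega(u(0))$ small enough relaxes to a solitary wave.
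\end{definition*}

For translation-invariant equations, the theory of asymptotic stability begins with Buslaev and Perelman \cite{BP93} in dimension one. In higher dimensions the main results are due to Cuccagna \cite{C01,C14} and Bambusi \cite{B13}; see the survey \cite{CM21}. These results are conditional. They assume that the linearized operator has no embedded eigenvalue and no threshold resonance, and that internal modes either are absent or satisfy a Fermi golden rule. They also need a smooth nonlinearity for which small solutions scatter. This excludes \eqref{eq} in the energy space: by \cite{FH21}, its standing waves can be stable only if $q<1+4/d$, and then both powers are mass-subcritical.

In dimension one, Martel \cite{M22,M24} proved unconditional local asymptotic stability for small solitons of the cubic-quintic equation, and Cuccagna and Maeda \cite{CM25} treated powers close to three. For the cubic equation in $\R^3$, whose soliton is unstable, the spectral assumptions behind the stable manifold of \cite{S09} were verified in \cite{CHS12,LY25}. We know of no earlier unconditional asymptotic stability theorem for a soliton of an explicit, local, translation-invariant Schr\"odinger equation in dimension $d\ge2$.

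Our starting point is the work of Fukaya and Hayashi \cite{FH26} on the endpoint $\omega=0$. Assuming $\phi_0\in L^2$, they showed that $\eta_\omega=\pt_\omega\phi_\omega$ converges locally as $\omega\downarrow0$ to a solution $\eta_0$ of $L_0^+\eta_0=-\phi_0$. The zero-frequency slope
\[
\Gamma=\int_{\R^d}\eta_0\phi_0\,dx\in[-\infty,\infty)
\]
is finite exactly when $\phi_0\in\cF(H^1)$, that is, $\jb x\phi_0\in L^2$. This is the case if $p<p_{\rm w}=1+4/(d+2)$. They proved that $\phi_0$ is unstable if $\Gamma<0$.

\subsection{Main result}
We show that the sign of $\Gamma$ governs the long-time dynamics near all standing waves of small frequency.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and assume that $\phi_0\in L^2(\R^d)$ and $\Gamma\ne0$. There exists $\omega_*>0$ such that the following hold for every $0<\omega<\omega_*$.
\begin{enumerate}
\item If $\Gamma>0$, then $e^{i\omega t}\phi_\omega$ is asymptotically stable.
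\item If $\Gamma<0$, then $e^{i\omega t}\phi_\omega$ is unstable, and there is $\delta>0$ such that every solution with $\sup_{t\ge0}\dist_\omega(u(t))\le\delta$ relaxes to a solitary wave.
\end{enumerate}
\end{theorem}

The first alternative occurs in every dimension.

\begin{theorem}\label{thm:pos}
Let $d\ge3$. The set of exponents $(p,q)$ with $p<p_{\rm w}$ and $\Gamma>0$ is open. It contains
\begin{enumerate}
\item every pair with $q=2p-1$ and $1<p\le1+2/(d+2)$;
\item for each $q\in(1,1+4/d)$, every pair $(p,q)$ with $p$ close enough to $1$.
\end{enumerate}
\end{theorem}

For example, the standing waves of small frequency of
\[
i\pt_tu+\Delta u-|u|^{1/3}u+|u|^{2/3}u=0,\qquad x\in\R^3,
\]
are asymptotically stable under arbitrary small $H^1$ perturbations. In all the examples of Theorem~\ref{thm:pos}\,(i), the nonlinearity is of long range and is not of class $C^2$.

We outline the proof. The limit $\omega\downarrow0$ is singular, because the spectral gap closes. However, the operators $L_\omega^\pm-\omega$ behave well as quadratic forms on $\dot H^1$, since the defocusing power makes their potentials positive outside a fixed ball. At $\omega=0$, the condition $\Gamma>0$ says that $L_0^+$ is positive on radial functions orthogonal to $\phi_0$. This positivity passes to $L_\omega^+-\omega$ and leaves no room for an internal mode or a threshold resonance.

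The radiation cannot be treated as a perturbation of a linear wave. We use instead that it is defocusing at small amplitude. A virial estimate on a large scale $A$ bounds its local energy by a localized norm. A resolvent estimate bounds that norm by $A^{-1/4}$ times the local energy. This two-step scheme comes from the one-dimensional works \cite{KMM17,M22,CM25}. In the present setting the virial controls mainly angular derivatives at infinity, and we absorb the focusing term by a Sobolev inequality on spheres. Finally, an interaction Morawetz estimate \cite{CKSTT04} gives decay in the whole space, in the spirit of \cite{V09}.

\subsection{Further results}
The nonlinear argument applies at any frequency without internal modes. For $0<\tau<\omega$ let $Z_\tau=H^1\times H^1$, and let
$Z_\omega=\{(\xi,\zeta)\in\dot H^1\times\dot H^1:\xi-\zeta\in L^2\}$.
We say that $\omega>0$ satisfies the \emph{gap condition} if, for every $0<\tau\le\omega$, the system
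\begin{equation}\label{sys}
L_\omega^+\xi=\tau\zeta,\qquad L_\omega^-\zeta=\tau\xi
\end{equation}
has no nonzero solution in $Z_\tau$.

\begin{theorem}\label{thm:gen}
Let $d\ge3$. Suppose that $\omega_0>0$ satisfies the gap condition and $M'(\omega_0)\ne0$. There is $\delta_0>0$ such that every solution of \eqref{eq} with
\begin{equation}\label{tube}
\sup_{t\ge0}\dist_{\omega_0}(u(t))\le\delta\le\delta_0
\end{equation}
relaxes to a solitary wave, and $|\omega_+-\omega_0|+|c_+|\lesssim\delta$.
\end{theorem}

No assumption on embedded eigenvalues is needed. They were excluded in dimension one by Collot, Germain and Pacherie \cite{CGP25}, for the cubic equation in $\R^3$ by Li and Yang \cite{LY25}, and for pure powers by Kim \cite{K26}. These papers do not cover \eqref{eq}, so we prove the statement we need in Appendix~\ref{app}, by a positivity argument from infinity in the spirit of \cite{CGP25}. We also use the identity $\lim_{\omega\downarrow0}M'(\omega)=\Gamma$. For finite $\Gamma$, it was proved in \cite{FH26} when $d\ge6$ and $p\ge d/(d-2)$, and we extend it to all cases with $d\ge3$.

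We do not treat $d=2$, where the virial weight loses its sign, nor the case $\Gamma=0$ or frequencies with internal modes. The constant $\delta_0$ depends on the frequency, and we make no claim about $\phi_0$ itself.

\subsection{Organization of the paper}
Section~\ref{sec:gs} recalls the properties of the ground states. Section~\ref{sec:gap} proves the gap condition for small $\omega$, and Section~\ref{sec:res} turns it into a resolvent estimate. Section~\ref{sec:vir} contains the modulation and virial estimates. Theorems~\ref{thm:main} and~\ref{thm:gen} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:pos} in Section~\ref{sec:pos}. Appendix~\ref{app} deals with the embedded spectrum.

\subsection*{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, $\jb{f,h}=\int fh\,dx$ and $\|\cdot\|=\|\cdot\|_{L^2}$. The space $\dot H^1$ consists of the $h\in L^{2^*}$ with $\nabla h\in L^2$. The subscripts $\rad$ and $\perp$ denote the subspaces of radial functions and of functions with zero spherical means. Quadratic forms act on real-valued functions. A form is \emph{positive} on a subspace if it is strictly positive at each nonzero element.

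\section{Ground states}\label{sec:gs}

This section collects the facts on $\phi_\omega$ that we quote, and deduces the signs of $L_\omega^\pm$.

\begin{proposition}[\cite{FH21,FH26}]\label{prop:gs}
The following statements hold.
\begin{enumerate}
\item Let $\omega\ge0$. The radial solution of \eqref{sp} with value $y>0$ at the origin has positive infimum if $y<\phi_\omega(0)$ and changes sign if $y>\phi_\omega(0)$. Moreover, $\phi_\omega(0)>1$ and $\phi_\omega'(r)<0$ for $r>0$.
\item Let $\omega\ge0$. The regular radial solution of $L_\omega^+v=0$ with $v(0)=1$ has exactly one zero and does not tend to $0$ at infinity.
\item The map $(0,\infty)\ni\omega\mapsto\phi_\omega\in H^1$ is $C^1$, and $L_\omega^+\eta_\omega=-\phi_\omega$. As $\omega\downarrow0$, $\phi_\omega\to\phi_0$ locally uniformly, and $\phi_\omega\lesssim\phi_0\lesssim\jb x^{-2/(p-1)}$ uniformly for $0<\omega<1$.
\item If $\phi_0\in\cF(H^1)$, then $\eta_\omega\to\eta_0$ locally uniformly and $\eta_0\in\dot H^1_\rad$. If $\phi_0\in L^2\setminus\cF(H^1)$, then $M'(\omega)\to\Gamma=-\infty$.
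\end{enumerate}
\end{proposition}

In \cite{FH26}, see Appendix~A for (i) and (ii), Proposition~2.4 and Section~4.2 for (iii), and Theorems~1.1, 1.2 and Section~8.2 for (iv). By standard elliptic estimates, $|\nabla\phi_\omega|\lesssim\phi_\omega$, and $\phi_\omega$, $\eta_\omega$ and their derivatives up to order two decay exponentially, locally uniformly in $\omega>0$.

Let $X=H^1$ if $\omega>0$ and $X=\dot H^1$ if $\omega=0$. By (iii) and Hardy's inequality, the forms of $L_\omega^\pm$ are continuous on $X$.

\begin{lemma}\label{lem:sign}
Let $\omega\ge0$ and $\phi=\phi_\omega$.
\begin{enumerate}
\item $L_\omega^-\ge0$ on $X$, and its form vanishes only on $\R\phi$.
\item $L_\omega^+\ge0$ on $X_\perp$, and there its form vanishes only on the span of the $\pt_j\phi$.
\item $\jb{L_\omega^+\phi,\phi}<0$, and $L_\omega^+$ has no kernel in $X_\rad$. If $\chi\in X_\rad$ and $\jb{L_\omega^+\chi,\chi}<0$, then $L_\omega^+$ is positive on $\{h\in X_\rad:\jb{L_\omega^+\chi,h}=0\}$.
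\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi=-\phi'$, so that $L_\omega^+\psi=-(d-1)r^{-2}\psi$. For $h\in C_c^\infty(\R^d\setminus\{0\})$,
\begin{align*}
\jb{L_\omega^-h,h}&=\int\phi^2|\nabla(h/\phi)|^2,\\
\jb{L_\omega^+h,h}&=\int\psi^2|\pt_r(h/\psi)|^2+\int\Bigl(|\nabla_Th|^2-\frac{d-1}{r^2}h^2\Bigr),
\end{align*}
where $\nabla_T$ is the angular part of the gradient. By density and Fatou's lemma, both identities hold on $X$ with ``$\ge$''. The last integral is nonnegative on $X_\perp$ and vanishes there only on spherical harmonics of degree one. This proves (i) and (ii).

By \eqref{sp}, $\|\phi\|_{L^{q+1}}^{q+1}>\|\phi\|_{L^{p+1}}^{p+1}$, which gives $\jb{L_\omega^+\phi,\phi}<0$. Let $v$ be as in Proposition~\ref{prop:gs}\,(ii), with zero $r_*$. Since $v\notin X$, the radial kernel is trivial. For radial test functions vanishing near $r_*$ we have $\jb{L_\omega^+h,h}=\int v^2|\nabla(h/v)|^2$. Hence $L_\omega^+\ge0$ on the hyperplane $\{h(r_*)=0\}$ of $X_\rad$, and the form cannot be negative on a plane. It is therefore nonnegative on the $L_\omega^+$-orthogonal complement of $\chi$. By the Cauchy--Schwarz inequality, a null vector in that complement lies in the kernel, so it is zero.
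\end{proof}

We also record a computation from \cite{FH26}. Suppose that $\omega>0$, or that $\omega=0$ and $\phi_0\in\cF(H^1)$. If $\jb{\eta_\omega,\phi_\omega}<0$, then $\psi_\omega=\phi_\omega-\|\phi_\omega\|^2\eta_\omega/\jb{\eta_\omega,\phi_\omega}$ satisfies
\begin{equation}\label{neg}
\jb{\psi_\omega,\phi_\omega}=0,\qquad
\jb{L_\omega^+\psi_\omega,\psi_\omega}=\jb{L_\omega^+\phi_\omega,\phi_\omega}+\frac{\|\phi_\omega\|^4}{\jb{\eta_\omega,\phi_\omega}}<0.
\end{equation}

\section{The spectral gap at small frequencies}\label{sec:gap}

In this section we transfer information from $\omega=0$ to small $\omega>0$. We work with the forms of $L_\omega^\pm-\omega$,
\[
\fq_\omega^\pm(h)=\int\bigl(|\nabla h|^2+V_\omega^\pm h^2\bigr),\qquad h\in\dot H^1.
\]
By Proposition~\ref{prop:gs}\,(iii), $V_\omega^\pm\to V_0^\pm$ locally uniformly, and $V_\omega^\pm\ge0$ outside a ball independent of $\omega\in[0,1)$. If $\phi_0\in\cF(H^1)$, then $\phi_\omega\to\phi_0$ in $\cF(H^1)$ by dominated convergence, and hence in $\dot H^{-1}$ by Hardy's inequality.

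\subsection{The zero-frequency limit}

\begin{proposition}\label{prop:slope}
If $\phi_0\in L^2$, then $M'(\omega)\to\Gamma$ as $\omega\downarrow0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:gs}\,(iv), we may assume $\phi_0\in\cF(H^1)$. Testing $L_\omega^+\eta_\omega=-\phi_\omega$ with $\eta_\omega$ and using the local convergence of $\eta_\omega$, we get
\[
\|\nabla\eta_\omega\|^2\le-\int V_\omega^+\eta_\omega^2-\jb{\phi_\omega,\eta_\omega}\le C+C\|\nabla\eta_\omega\|.
\]
Thus $\eta_\omega\rightharpoonup\eta_0$ in $\dot H^1$, and $M'(\omega)=\jb{\eta_\omega,\phi_\omega}\to\Gamma$.
\end{proof}

\begin{lemma}\label{lem:equiv}
Let $\phi_0\in\cF(H^1)$. Then $\Gamma>0$ if and only if $\fq_0^+$ is positive on $\{h\in\dot H^1_\rad:\jb{h,\phi_0}=0\}$.
\end{lemma}

\begin{proof}
We have $\fq_0^+(\eta_0)=-\Gamma$. If $\Gamma>0$, apply Lemma~\ref{lem:sign}\,(iii) with $\chi=\eta_0$. If $\Gamma=0$, positivity fails at $\eta_0$. If $\Gamma<0$, it fails at $\psi_0$ by \eqref{neg}.
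\end{proof}

\begin{lemma}\label{lem:lim}
Let $U_n$ be bounded continuous functions, nonnegative outside a fixed ball, with $U_n\to U$ locally uniformly. Let $Y\subset\dot H^1$ be a closed subspace and let $\ell_n\to\ell$ in $\dot H^{-1}$. If the form $\int(|\nabla h|^2+Uh^2)$, possibly infinite, is positive on $Y\cap\ker\ell$, then $\int(|\nabla h|^2+U_nh^2)$ is positive on $Y\cap\ker\ell_n$ for large $n$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are $h_n\in Y\cap\ker\ell_n$ with $\|\nabla h_n\|=1$ and $\int U_nh_n^2\le-1$. We may assume that $h_n\to h$ weakly in $\dot H^1$, strongly in $L^2_{\rm loc}$ and almost everywhere. Then $h\in Y\cap\ker\ell$ and $\|\nabla h\|\le1$. Using Fatou's lemma outside the ball, we get $\int Uh^2\le-1$. So $h\ne0$ and the form is nonpositive at $h$, a contradiction.
\end{proof}

Lemmas~\ref{lem:sign}, \ref{lem:equiv} and~\ref{lem:lim} give the following for all small $\omega>0$. In (a) and (b) we take $\ell_n=0$, and in (c) we take $\ell_n=\phi_{\omega_n}$.
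\begin{enumerate}[label=\textup{(\alph*)}]
\item On $\dot H^1_\perp$, the form $\fq_\omega^-$ is positive, and $\fq_\omega^+$ is positive on a subspace of codimension at most $d$.
\item Each of $\fq_\omega^\pm$ is positive on a hyperplane of $\dot H^1_\rad$.
\item If $\Gamma>0$, both $\fq_\omega^\pm$ are positive on $\{h\in\dot H^1_\rad:\jb{h,\phi_\omega}=0\}$.
\end{enumerate}

\subsection{Absence of internal modes}

\begin{proposition}\label{prop:gap}
Assume that $\phi_0\in L^2$ and $\Gamma\ne0$. Every sufficiently small $\omega>0$ satisfies the gap condition.
\end{proposition}

\begin{proof}
Take $\omega$ so small that (a)--(c) hold and $M'(\omega)$ has the sign of $\Gamma$. Write $\phi=\phi_\omega$ and let $0<\tau\le\omega$. On $Z_\tau$ define
\[
\cQ(\xi,\zeta)=\fq_\omega^+(\xi)+\fq_\omega^-(\zeta)+(\omega-\tau)(\|\xi\|^2+\|\zeta\|^2)+\tau\|\xi-\zeta\|^2,
\]
where the third term is omitted if $\tau=\omega$. On $H^1\times H^1$ we have
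\[
\cQ(\xi,\zeta)=\jb{L_\omega^+\xi,\xi}+\jb{L_\omega^-\zeta,\zeta}-2\tau\jb{\xi,\zeta}.
\]
Test functions are dense in $Z_\tau$, so a real solution of \eqref{sys} in $Z_\tau$ is $\cQ$-orthogonal to all of $Z_\tau$. Such a vector must vanish if $\cQ$ is positive on a subspace of codimension at most $k$ and negative on a subspace of dimension $k$. We treat the radial and nonradial parts separately.

On the nonradial part, $\cQ$ is positive on a subspace of codimension at most $d$, by (a). For small $\eps>0$, it is negative on the span of the $d$ vectors $(\pt_j\phi,\eps\pt_j\phi)$, since they are $\cQ$-orthogonal and
$\cQ(\pt_j\phi,\eps\pt_j\phi)=-2\tau\eps\|\pt_j\phi\|^2+O(\eps^2)$.

Consider the radial part when $\Gamma<0$. By (b), $\cQ$ is positive on a subspace of codimension at most two. By \eqref{neg}, its Gram matrix on $(\psi_\omega,0)$ and $(\eps\phi,\phi)$ is
\[
\begin{pmatrix}\jb{L_\omega^+\psi_\omega,\psi_\omega}&O(\eps)\\O(\eps)&-2\tau\eps\|\phi\|^2+O(\eps^2)\end{pmatrix},
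\]
which is negative definite for small $\eps>0$.

Finally, let $\Gamma>0$ and let $(\xi,\zeta)$ be a radial solution. Testing with $(0,\phi)$ gives $\jb{\xi,\phi}=0$. Choose $b$ with $\jb{\zeta-b\phi,\phi}=0$. Since $\cQ(0,\phi)=0$, we have $\cQ(\xi,\zeta-b\phi)=0$. By (c), $\xi=0$, and then $\zeta=0$ by \eqref{sys}.
\end{proof}

\section{A resolvent estimate}\label{sec:res}

We now prove the linear estimate used in the nonlinear argument. It is needed only for compactly supported functions, so no spectral projection or dispersive estimate enters.

Fix $\omega>0$ and write $\phi=\phi_\omega$. Put $V_\omega=\frac12(V_\omega^++V_\omega^-)$ and $W_\omega=\frac12(V_\omega^+-V_\omega^-)$. For $\tau\in\R$ let
\[
\cL(\tau)=\begin{pmatrix}-\Delta+\omega-\tau&0\\0&-\Delta+\omega+\tau\end{pmatrix}+\mathcal V,\qquad
\mathcal V=\begin{pmatrix}V_\omega&W_\omega\\W_\omega&V_\omega\end{pmatrix}.
\]
The equation $\cL(\tau)(f,h)=0$ is \eqref{sys} for $(\xi,\zeta)=(f+h,f-h)$. Set
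\[
\Phi_0=(\phi,-\phi),\quad\Xi_0=(\phi,\phi),\quad\Phi_j=(\pt_j\phi,\pt_j\phi),\quad\Xi_j=(\pt_j\phi,-\pt_j\phi),
\]
so that $\cL(\tau)\Phi_k=-\tau\Xi_k$ for $0\le k\le d$. For a $\C^2$-valued function $\bw$, let $\Lambda(\bw)=|\int\phi\bw|+\sum_j|\int\pt_j\phi\,\bw|$.

We use the classical bounds for $R^\pm(z)=(-\Delta-z\mp i0)^{-1}$ in $d\ge3$; see \cite{A75,JK79,PV99}. Uniformly in $z\in\R$,
\begin{equation}\label{free}
\|\jb x^{-7/4}R^\pm(z)F\|_{H^1}+\jb z^{1/2}\|\jb x^{-7/4}R^\pm(z)F\|\lesssim\|\jb x^{3/4}F\|,
\end{equation}
and, by duality,
\begin{equation}\label{dual}
\|\jb x^{-3/4}R^\pm(z)F\|\lesssim\|\jb x^{7/4}F\|_{H^{-1}}.
\end{equation}
The kernel of $R^\pm(z)$ is continuous in $z\in\R$ with values in $L^1_{\rm loc}$. If $k>0$ and $\jb x^{3/4}F\in L^2$, then $f=R^\pm(k^2)F$ satisfies the radiation condition \cite{AH76}
\begin{equation}\label{somm}
\lim_{\rho\to\infty}\frac1\rho\int_{|x|<\rho}|\pt_rf\mp ikf|^2\,dx=0.
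\end{equation}

\begin{proposition}\label{prop:res}
Assume the gap condition and $M'(\omega)\ne0$. For every $\eps>0$ there is $C_\eps$ with the following property. Let $\tau\in\R$ and $\mu\in\C^{d+1}$, and let $\bw\in H^1(\R^d,\C^2)$ have compact support and satisfy
$\cL(\tau)\bw=\sum_k\mu_k\Xi_k+\bF_1+\bF_2$. Then
\[
\|\jb x^{-2}\bw\|\le\eps|\mu|+C_\eps\bigl(\|\jb x^{3/4}\bF_1\|+\|\jb x^{7/4}\bF_2\|_{H^{-1}}+\Lambda(\bw)\bigr).
\]
\end{proposition}

\begin{proof}
Otherwise there are sequences with $\|\jb x^{-2}\bw_n\|=1$ and $|\mu_n|\le1/\eps$ along which the last parenthesis tends to zero. Let $\cR^\pm(\tau)=\operatorname{diag}(R^\pm(\tau-\omega),R^\pm(-\tau-\omega))$. Since $\bw_n$ has compact support, we have for \emph{both} signs
\[
\bw_n=\cR^\pm(\tau_n)(\mathbf G_n+\bF_{1,n}+\bF_{2,n}),\qquad
\mathbf G_n=\sum_k\mu_{n,k}\Xi_k-\mathcal V\bw_n.
\]
By \eqref{free} and \eqref{dual}, the contributions of $\bF_{1,n}$ and $\bF_{2,n}$ tend to zero in the norm $\|\jb x^{-2}\cdot\|$. Also, $\jb x^{3/4}\mathbf G_n$ is bounded in $L^2$. Hence \eqref{free} shows that $\tau_n$ is bounded and that $\jb x^{-2}\bw_n$ is precompact in $L^2$. Passing to a subsequence, we find $\tau$, $\mu$ and $\bw\ne0$ with $\jb x^{-2}\bw\in L^2$ and
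\[
\bw=\cR^\pm(\tau)\Bigl(\sum_k\mu_k\Xi_k-\mathcal V\bw\Bigr),\qquad\Lambda(\bw)=0.
\]

Suppose that $\tau\ne0$. Then $(f,h)=\bw+\tau^{-1}\sum_k\mu_k\Phi_k$ satisfies $(f,h)=-\cR^\pm(\tau)\mathcal V(f,h)$ for both signs. We claim that it vanishes. Exchanging the components if necessary, we may assume $\tau>0$, so that $h\in H^2$. If $\tau<\omega$, then $f\in H^2$, and if $\tau=\omega$, then $f\in\dot H^1$. In both cases the gap condition gives $f=h=0$. If $\tau>\omega$, then $f$ satisfies \eqref{somm} for both signs, so $\rho^{-1}\int_{|x|<\rho}|f|^2\to0$. Proposition~\ref{prop:emb} then gives $f=h=0$. Thus $\bw$ lies in the span of the $\Phi_k$, and $\Lambda(\bw)=0$ forces $\bw=0$.

Suppose that $\tau=0$. Then $\bw=(f,h)\in H^2$, and
\[
L_\omega^+(f+h)=2\mu_0\phi,\qquad L_\omega^-(f-h)=2\sum_j\mu_j\pt_j\phi.
\]
Since $L_\omega^-(x_j\phi)=-2\pt_j\phi$, Lemma~\ref{lem:sign} gives constants $b_k$ with
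\[
f+h=-2\mu_0\eta_\omega+\sum_jb_j\pt_j\phi,\qquad f-h=-\sum_j\mu_jx_j\phi+b_0\phi.
\]
Both functions are orthogonal to $\phi$ and $\nabla\phi$. As $M'(\omega)\ne0$ and $\jb{x_j\phi,\pt_j\phi}\ne0$, all coefficients vanish. Again $\bw=0$, a contradiction.
\end{proof}

\section{Modulation and virial estimates}\label{sec:vir}

From now on $\omega_0$ is as in Theorem~\ref{thm:gen}, and $u$ satisfies \eqref{tube} with $\delta$ small. Implicit constants depend only on $d$, $p$, $q$ and $\omega_0$.

\subsection{Modulation}
By the implicit function theorem there are $C^1$ functions $\omega(t)$, $c(t)$, $\gamma(t)$, $y(t)$ such that the function $v$ defined by
\[
u(t,x+y)=e^{i\gamma+ic\cdot x/2}\bigl(\phi_\omega(x)+v(t,x)\bigr)
\]
satisfies
\begin{equation}\label{orth}
\int v\phi_\omega=0,\qquad\int v\nabla\phi_\omega=0,\qquad\|v\|_{H^1}+|\omega-\omega_0|+|c|\lesssim\delta.
\end{equation}
Indeed, at $u=\phi_{\omega_0}$ the Jacobian of these $2d+2$ real conditions is diagonal, and its entries are nonzero multiples of $M'(\omega_0)$, $\|\phi_{\omega_0}\|^2$ and $\|\pt_j\phi_{\omega_0}\|^2$.

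Write $\phi=\phi_{\omega(t)}$ and $\eta=\eta_{\omega(t)}$, and set
$m_0=\dot\gamma-\omega-\frac12c\cdot\dot y+\frac14|c|^2$ and $m=\dot y-c$. Then
\begin{equation}\label{veq}
i\pt_tv+\Delta v-\omega v-g(v)=\bigl(m_0+\tfrac12\dot c\cdot x+im\cdot\nabla\bigr)v+\cE+\cM,
\end{equation}
where
\[
\cE=g(\phi+v)-g(\phi)-g(v),\qquad
\cM=\bigl(m_0+\tfrac12\dot c\cdot x+im\cdot\nabla\bigr)\phi-i\dot\omega\eta.
\]
Let $G(u)=|u|^{p+1}/(p+1)-|u|^{q+1}/(q+1)$. We also need
\begin{align*}
N&=g(\phi+v)-g(\phi)-V_\omega v-W_\omega\bar v,\\
H&=G(\phi+v)-G(\phi)-g(\phi)\Re v-G(v).
\end{align*}
Fix $\sigma>0$ such that, for $\omega$ near $\omega_0$,
\[
\phi^{p-1}+\jb x\sum_{k\le2}\bigl(|\nabla^k\phi|+|\nabla^k\eta|\bigr)\lesssim e^{-3\sigma|x|}.
\]

\begin{lemma}\label{lem:pt}
We have $|N|\lesssim|v|^{\min(p,2)}+|v|^q$ and
\[
|\cE||v|+|H|+\phi|N|\lesssim e^{-3\sigma|x|}\bigl(|v|^2+|v|^{q+1}\bigr).
\]
\end{lemma}

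\begin{proof}
Consider the contribution of one power $s\in\{p,q\}$. If $|v|\le\phi/2$, then $|\cE|\lesssim\phi^{s-1}|v|$ and $|N|\lesssim\phi^{s-2}|v|^2$. If $|v|>\phi/2$, then $|\cE|\lesssim\phi|v|^{s-1}$ and $|N|\lesssim|v|^s$. In the second case, $\phi|v|^s\lesssim\phi^{s-1}|v|^2$ when $s\le2$, and $\phi|v|^s\le\phi(|v|^2+|v|^{q+1})$ when $s>2$. This gives the bounds on $\cE$ and $N$. For $H$, use $H=\int_0^1\Re(\overline{\cE(\theta v)}\,v)\,d\theta$.
\end{proof}

We measure $v$ near the soliton by
\[
\sn(t)^2=\int e^{-2\sigma|x|}\bigl(|v|^2+|v|^{q+1}\bigr)\,dx\lesssim\delta^2.
\]

\begin{lemma}\label{lem:mod}
We have $|m_0|+|m|\lesssim\sn$ and $|\dot\omega|+|\dot c|\lesssim\sn^2$.
\end{lemma}

\begin{proof}
Multiply \eqref{veq} by $\phi$ or $\pt_j\phi$, integrate, and use the time derivative of \eqref{orth}. Since $L_\omega^-\phi=L_\omega^+\pt_j\phi=0$, we obtain
\begin{align*}
m_0\|\phi\|^2-i\dot\omega M'(\omega)&=-\jb{\Re v,L_\omega^+\phi}+e_0,\\
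-\tfrac14\dot c_j\|\phi\|^2+im_j\|\pt_j\phi\|^2&=-i\jb{\Im v,L_\omega^-\pt_j\phi}+e_j.
\end{align*}
By Lemma~\ref{lem:pt} and $|\nabla\phi|\lesssim\phi$, we have $|e_k|\lesssim\sn^2+\sn(|m_0|+|m|+|\dot\omega|+|\dot c|)$. The two linear terms are $O(\sn)$, and they do not appear in the equations for $\dot\omega$ and $\dot c$. The lemma follows because $\sn$ is small.
\end{proof}

\subsection{Local conservation laws}
Put $\varrho=|v|^2$, $J=\Im(\bar v\nabla v)$ and
\[
P(v)=\frac{p-1}{p+1}|v|^{p+1}-\frac{q-1}{q+1}|v|^{q+1}.
\]
It follows from \eqref{veq} that, in the sense of distributions,
\begin{align}
\pt_t\varrho&=-2\dv J+m\cdot\nabla\varrho+S,\label{mass}\\
\pt_tJ_k&=-2\sum_l\pt_l\Re(\pt_k\bar v\,\pt_lv)+\tfrac12\pt_k\Delta\varrho-\pt_kP(v)+m\cdot\nabla J_k-\tfrac12\dot c_k\varrho+T_k.\label{mom}
\end{align}
Here $S=2\Im(\bar v(\cE+\cM))$, and $T$ acts on vector fields $Y$ by
\[
\jb{T,Y}=\Re\int\overline{(\cE+\cM)}\,(2Y\cdot\nabla v+v\dv Y).
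\]
The chain rule gives $\Re(\bar\cE\nabla v)=\nabla H-\nabla\phi\Re N$. Hence
\begin{equation}\label{Tform}
\begin{split}
\jb{T,Y}={}&\int\Bigl(\bigl(\Re(\bar\cE v)-2H\bigr)\dv Y-2Y\cdot\nabla\phi\Re N\Bigr)\\
&-\Re\int\bigl(2Y\cdot\nabla\bar\cM+\bar\cM\dv Y\bigr)v.
\end{split}
\end{equation}
These computations are legitimate for $H^2$ solutions. With $T$ given by \eqref{Tform}, every term is continuous with respect to $u\in H^1$. So \eqref{mass} and \eqref{mom} extend to $H^1$ solutions by persistence of $H^2$ regularity and continuous dependence \cite{C03}. Lemmas~\ref{lem:pt} and~\ref{lem:mod} yield
\begin{equation}\label{src}
\|S\|_{L^1}\lesssim\sn^2,\qquad
|\jb{T,Y}|\lesssim\sn^2\sup_x\frac{|Y|+|\dv Y|}{\jb x}.
\end{equation}

\subsection{The virial estimate}
For $A\ge1$ let $a=a_A=A^2\jb{x/A}$ be the Morawetz weight, as in \cite{LS78}. Then $|\nabla a|\le\min(|x|,A)$. The Hessian of $a$ has eigenvalue $\jb{x/A}^{-3}$ in the radial direction and $\jb{x/A}^{-1}$ in the angular directions. Moreover,
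\begin{equation}\label{bilap}
-A^2\Delta^2a=\frac{(d-1)(d-3)}{\jb{x/A}^3}+\frac{6(d-3)}{\jb{x/A}^5}+\frac{15}{\jb{x/A}^7}\ge\frac{15}{\jb{x/A}^7}.
\end{equation}
We write $D_A(w)=\int\nabla^2a(\nabla w,\nabla\bar w)$, and note that $D_A(|w|)\le D_A(w)$. The next lemma shows that small energy suffices to neutralize the focusing power, although $w$ need not be bounded.

\begin{lemma}\label{lem:foc}
There is $\delta_1>0$, independent of $A\ge1$, such that
\[
\int\Delta a\,P(w)\ge-D_A(|w|)\qquad\text{whenever }\|w\|_{H^1}\le\delta_1.
\]
\end{lemma}

\begin{proof}
Choose $b>0$ so that $P(w)\gtrsim|w|^{p+1}$ for $|w|\le2b$, and put $f=(|w|-b)_+$. Since $q+1<2^*$, there are $c_1,C_1>0$ such that
\[
P(w)\ge c_1f^2-C_1f^{2^*}.
\]
Let $\Sigma_r=\{|x|=r\}$ and $s=2(d-1)/(d-2)$. Integrating $\pt_r(f^s)$ along rays gives
\[
\int_{\Sigma_r}f^s\le s\int f^{s-1}|\nabla f|\lesssim\|\nabla f\|^s.
\]
The Gagliardo--Nirenberg inequality on the sphere, in its scale-invariant form, is
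\[
\int_{\Sigma_r}f^{2^*}\lesssim\|f\|_{L^s(\Sigma_r)}^{2^*-2}\int_{\Sigma_r}\bigl(|\nabla_Tf|^2+r^{-2}f^2\bigr).
\]
We multiply this by $\Delta a$, which is comparable to $\jb{x/A}^{-1}$, and integrate over $r\ge1$. On the unit ball we use the Sobolev inequality and $\nabla^2a\gtrsim I$. The result is
\[
\int\Delta a\,f^{2^*}\lesssim\|w\|_{H^1}^{2^*-2}\Bigl(D_A(f)+\int\Delta a\,f^2\Bigr).
\]
Since $D_A(f)\le D_A(|w|)$, the lemma follows for small $\delta_1$.
\end{proof}

Define
\[
\|v\|_A^2=\int\jb{x/A}^{-7}\bigl(|\nabla v|^2+A^{-2}|v|^2\bigr)\,dx.
\]

\begin{proposition}\label{prop:vir}
If $\delta$ is small and $A\delta^2\le1$, then, for all $t_1>0$,
\[
\int_0^{t_1}\|v\|_A^2\,dt\lesssim A\delta^2+\int_0^{t_1}\sn^2\,dt,
\]
with a constant independent of $A$ and $t_1$.
\end{proposition}

\begin{proof}
Let $I(t)=\int\nabla a\cdot J$, so that $|I|\lesssim A\delta^2$. By \eqref{mom},
\[
\dot I=2D_A(v)-\frac12\int\varrho\,\Delta^2a+\int\Delta a\,P(v)-\int\nabla^2a(m,J)-\frac{\dot c}2\cdot\int\varrho\nabla a+\jb{T,\nabla a}.
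\]
Since $0\le\nabla^2a\le I$, the fourth term is $O(\sn\delta D_A(v)^{1/2})$. The fifth is $O(A\delta^2\sn^2)$ by Lemma~\ref{lem:mod}. The sixth is $O(\sn^2)$ by \eqref{src}, uniformly in $A$. Lemma~\ref{lem:foc} now gives
\[
\dot I\ge\frac12D_A(v)-\frac12\int\varrho\,\Delta^2a-C\sn^2\ge\frac12\|v\|_A^2-C\sn^2,
\]
and we integrate in time.
\end{proof}

\section{Proof of asymptotic stability}\label{sec:proof}

We first prove integrated decay near the soliton, and then decay in the whole space.

\subsection{Local decay}

\begin{proposition}\label{prop:loc}
If $\delta$ is small enough, then $\int_0^\infty\sn(t)^2\,dt\lesssim\delta^2$.
\end{proposition}

\begin{proof}
Let $\chi_A(x)=\chi(x/A)$, where $\chi$ is a smooth cutoff equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $t_1>2$. Let $\vartheta(t)$ be the continuous piecewise linear function which equals $1$ on $[1,t_1-1]$ and $0$ outside $[0,t_1]$. We denote by $o_A(1)$ any quantity that tends to zero as $\delta\to0$ for fixed $A$, uniformly in time. Put
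\[
\mathsf N^2=\int_0^{t_1}\sn^2\,dt,\qquad\mathsf K^2=\int_0^{t_1}\|v\|_A^2\,dt.
\]

\emph{Step 1: the localized equation.}
By \eqref{veq}, the function $w=\vartheta\chi_Av$ solves
\[
i\pt_tw+\Delta w-\omega_0w-V_{\omega_0}w-W_{\omega_0}\bar w=\vartheta(m_0+im\cdot\nabla)\phi_{\omega_0}+F_1+F_2,
\]
where
\begin{align*}
F_1={}&\vartheta\bigl(2\nabla\chi_A\cdot\nabla v+v\Delta\chi_A\bigr)+\vartheta(\chi_A-1)(m_0+im\cdot\nabla)\phi_{\omega_0},\\
F_2={}&i\dot\vartheta\chi_Av+\vartheta\chi_A\Bigl[N+(\omega-\omega_0+V_\omega-V_{\omega_0})v+(W_\omega-W_{\omega_0})\bar v\\
&\qquad+\bigl(m_0+\tfrac12\dot c\cdot x+im\cdot\nabla\bigr)v+\cM-(m_0+im\cdot\nabla)\phi_{\omega_0}\Bigr].
\end{align*}
Directly from the definition of $\|v\|_A$ and Lemma~\ref{lem:mod},
\[
\|\jb x^{3/4}F_1\|\lesssim A^{-1/4}(\|v\|_A+\sn).
\]
For $s\in\{\min(p,2),q\}$ we have $L^{(s+1)/s}\subset H^{-1}$ and $\|v\|_{L^{s+1}(|x|\le2A)}^s\le C_A\delta^{s-1}\|v\|_A$. Together with Lemma~\ref{lem:pt}, this controls $N$. The other terms in the bracket are controlled by Lemma~\ref{lem:mod} and the continuity of $\phi_\omega$ in $\omega$. Thus
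\[
\|\jb x^{7/4}F_2\|_{H^{-1}}\le C_A\delta|\dot\vartheta|+o_A(1)(\|v\|_A+\sn).
\]
By \eqref{orth}, $\int\chi_Av\phi_{\omega_0}=\int v(\chi_A\phi_{\omega_0}-\phi_\omega)$, and likewise for $\nabla\phi_{\omega_0}$. Hence, with $\Lambda$ defined at the frequency $\omega_0$,
\[
\Lambda(w,\bar w)\lesssim(A^{-1}+o_A(1))\,\sn.
\]

\emph{Step 2: Fourier transform in time.}
Let $\bw(\tau)=\int e^{i\tau t}(w,\bar w)\,dt$. This function has compact support in $x$. It satisfies the equation in Proposition~\ref{prop:res} at the frequency $\omega_0$, where $-\mu$ is the Fourier transform of $\vartheta(m_0,im)$ and $-\bF_j$ is that of $(F_j,\bar F_j)$. By that proposition, Plancherel's theorem and Step~1,
\begin{equation}\label{smooth}
\|\jb x^{-2}w\|_{L^2_{t,x}}\le C\eps\mathsf N+C_\eps\bigl(A^{-1/4}+o_A(1)\bigr)(\mathsf N+\mathsf K)+C_{\eps,A}\delta.
\end{equation}

\emph{Step 3: conclusion.}
The H\"older and Sobolev inequalities give
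\[
\int e^{-2\sigma|x|}|v|^{q+1}\lesssim\delta^{q-1}\|e^{-\sigma|x|}v\|_{H^1}^2\lesssim\delta^{q-1}\bigl(\|e^{-\sigma|x|}v\|^2+\|v\|_A^2\bigr).
\]
Also, $e^{-\sigma|x|}\lesssim A^{-2}\jb{x/A}^{-7/2}$ for $|x|\ge A$. Therefore
\[
\sn\lesssim\|\jb x^{-2}\chi_Av\|+\bigl(A^{-1}+\delta^{(q-1)/2}\bigr)\|v\|_A.
\]
We use this on $[1,t_1-1]$, and $\sn\lesssim\delta$ on the two remaining unit intervals. It follows that $\mathsf N$ is bounded by the right-hand side of \eqref{smooth}, with new constants. Proposition~\ref{prop:vir} gives $\mathsf K\lesssim\mathsf N+A^{1/2}\delta$, so
\[
\mathsf N\le\bigl(C\eps+C_\eps A^{-1/4}+C_\eps\,o_A(1)\bigr)\mathsf N+C_{\eps,A}\delta.
\]
Choose $\eps$ small, then $A$ large, and then $\delta$ small. We get $\mathsf N\lesssim\delta$, uniformly in $t_1$.
\end{proof}

\subsection{Decay of the radiation}

\begin{proposition}\label{prop:dec}
If $\delta$ is small enough, then $\|v(t)\|_{L^s}\to0$ as $t\to\infty$ for all $2<s<2^*$.
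\end{proposition}

\begin{proof}
Let $a=a_1=\jb x$, and define
\[
\mathcal I(t)=\iint\varrho(x')\,\nabla a(x-x')\cdot J(x)\,dx\,dx'=O(\delta^4).
\]
We differentiate using \eqref{mass} and \eqref{mom}. The terms containing $m$ cancel by translation invariance. The term containing $\dot c$ vanishes because $\nabla a$ is odd. By \eqref{src}, the terms containing $S$ and $T$ are $O(\delta^2\sn^2)$. With all derivatives of $a$ evaluated at $x-x'$, we obtain
\begin{align*}
\dot{\mathcal I}={}&\iint\varrho(x')\Bigl(2\nabla^2a(\nabla v,\nabla\bar v)-\tfrac12\varrho\,\Delta^2a+\Delta a\,P(v)\Bigr)(x)\\
&-2\iint\nabla^2a\bigl(J(x),J(x')\bigr)+O(\delta^2\sn^2).
\end{align*}
Almost everywhere,
\[
\nabla^2a(\nabla v,\nabla\bar v)=\nabla^2a(\nabla|v|,\nabla|v|)+\varrho^{-1}\nabla^2a(J,J),
\]
where the last term is taken to be zero on $\{v=0\}$. The Cauchy--Schwarz inequality and the symmetry in $(x,x')$ give
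\[
\iint\nabla^2a\bigl(J(x),J(x')\bigr)\le\iint\frac{\varrho(x')}{\varrho(x)}\nabla^2a\bigl(J(x),J(x)\bigr).
\]
Now apply Lemma~\ref{lem:foc} to $v(\cdot+x')$ for each $x'$, and use \eqref{bilap}. This yields
\[
\dot{\mathcal I}\ge\iint\frac{\varrho(x)\varrho(x')}{\jb{x-x'}^7}\,dx\,dx'-C\delta^2\sn^2.
\]
Let $\nu(t)=\sup_{x_0}\int\chi(x-x_0)\varrho(t,x)\,dx$. The double integral is bounded below by a multiple of $\nu^2$, so $\nu\in L^2(0,\infty)$ by Proposition~\ref{prop:loc}. By \eqref{mass}, $\nu$ is Lipschitz. Hence $\nu(t)\to0$. Since $v$ is bounded in $H^1$, the vanishing lemma of Lions \cite[Lemma~I.1]{L84} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
By Lemma~\ref{lem:mod} and Proposition~\ref{prop:loc}, $\dot\omega$ and $\dot c$ are integrable. So $\omega(t)\to\omega_+$ and $c(t)\to c_+$, and $|\omega_+-\omega_0|+|c_+|\lesssim\delta$ by \eqref{orth}. Proposition~\ref{prop:dec} gives the convergence in $L^s$. It also gives $\sn(t)\to0$, and hence $\dot y=c+m\to c_+$.
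\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:slope} and~\ref{prop:gap}, every small $\omega>0$ satisfies the gap condition, and $M'(\omega)$ has the sign of $\Gamma$. Lemma~\ref{lem:sign} supplies the hypotheses of \cite{GSS87,GSS90,W86}. If $\Gamma>0$, the standing wave is therefore stable. All solutions starting close enough to it satisfy \eqref{tube}, and Theorem~\ref{thm:gen} applies. If $\Gamma<0$, it is unstable, and the remaining assertion is Theorem~\ref{thm:gen}.
\end{proof}

\section{Exponents with positive slope}\label{sec:pos}

This section proves Theorem~\ref{thm:pos}. When $q=2p-1$, the profile $\phi_0$ is explicit, as for the two focusing powers in \cite{LN88}, and $\eta_0$ turns out to be explicit as well.

\begin{proof}[Proof of Theorem~\ref{thm:pos}\,\textup{(i)}]
Put $\alpha=1/(p-1)$, so that $2\alpha\ge d+2$. The functions $e_k=(1+|x|^2)^{-k}$ satisfy
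\[
-\Delta e_k=2k(d-2k-2)e_{k+1}+4k(k+1)e_{k+2}.
\]
In particular, with $\kappa=2\alpha+2-d>0$,
\[
-\Delta e_\alpha+2\alpha\kappa\,e_\alpha^p-4\alpha(\alpha+1)e_\alpha^q=0.
\]
By uniqueness, $\phi_0$ is a positive multiple of a dilate of $e_\alpha$. This rescaling does not change the sign of $\Gamma$, and it transforms $L_0^+$ into a positive multiple of
\[
L=-\Delta+2(\alpha+1)\kappa\,e_1-4(\alpha+1)(\alpha+2)e_2.
\]
A direct computation gives
\[
Le_{\alpha-1}=4(3\alpha+1-d)e_\alpha-8(2\alpha+1)e_{\alpha+1},\qquad
L(e_\alpha-2e_{\alpha+1})=2\kappa e_{\alpha+1}.
\]
Hence
\[
\eta=\frac{1}{4(3\alpha+1-d)}\Bigl(\frac{4(2\alpha+1)}{\kappa}(2e_{\alpha+1}-e_\alpha)-e_{\alpha-1}\Bigr)
\]
solves $L\eta=-e_\alpha$. It belongs to $\dot H^1_\rad$, where $L$ has no kernel, so it corresponds to $\eta_0$. Using $\int e_{k+1}=(1-\frac d{2k})\int e_k$, we find
\[
\int\eta e_\alpha=\frac{\int e_{2\alpha}}{2(3\alpha+1-d)}\Bigl(\frac{(2\alpha+1)(2\alpha-d)}{\alpha\kappa}-\frac{2\alpha-1}{4\alpha-2-d}\Bigr).
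\]
Since $2\alpha\ge d+2$, we have $2\alpha-d\ge\kappa/2$ and $4\alpha-2-d\ge2\alpha$. The first fraction in the parenthesis is thus at least $(2\alpha+1)/(2\alpha)$, and the second is at most $(2\alpha-1)/(2\alpha)$. So $\Gamma>0$.
\end{proof}

\begin{proof}[Proof of openness and of Theorem~\ref{thm:pos}\,\textup{(ii)}]
Let $(p_n,q_n)\to(p,q)$ with $p_n>1$. Suppose that either $1<p<p_{\rm w}$ and $\Gamma(p,q)>0$, or $p=1<q<1+4/d$. We must show that $\Gamma(p_n,q_n)>0$ for large $n$. Denote the zero-frequency profiles by $\varphi_n$ and $\varphi$. When $p=1$, $\varphi$ is the ground state of $-\Delta\varphi+\varphi=\varphi^q$, for which Proposition~\ref{prop:gs}\,(i) also holds \cite{K89,M93}.

We first show that $\varphi_n(0)\to\varphi(0)$. A radial solution $f$ of the limit equation with $f(0)>\varphi(0)$ changes sign. If $0<f(0)<\varphi(0)$, then $f$ has positive infimum, and its nonincreasing energy $\frac12f'^2-G(f)$ tends to $-G(1)<0$; see \cite{BLP81}. So the energy is negative at some finite radius, up to which $f$ is positive. Both properties persist for the exponents $(p_n,q_n)$, and the second keeps the solution away from zero at all radii. Proposition~\ref{prop:gs}\,(i) now gives $\varphi_n(0)\to\varphi(0)$. Hence $\varphi_n\to\varphi$ locally uniformly.

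Fix $k>(d+2)/2$ with $k(p-1)<2$. Since the $\varphi_n$ are decreasing, there is $R\ge2k$ such that $\varphi_n^{q_n-p_n}\le\min(1/2,p_n/q_n)$ for $r\ge R$ and large $n$. In that region $\Delta\varphi_n\ge\frac12\varphi_n^{p_n}$, while $b=(R/r)^k$ satisfies $\Delta b\le k^2r^{-2}b\le\frac12b^{p_n}$. The comparison principle gives $\varphi_n\le b$ for $r\ge R$. Thus $\varphi_n\to\varphi$ in $\cF(H^1)\subset\dot H^{-1}$.

The potentials $U_n=p_n\varphi_n^{p_n-1}-q_n\varphi_n^{q_n-1}$ are nonnegative for $r\ge R$ and converge locally uniformly to $U=p\varphi^{p-1}-q\varphi^{q-1}$. The form of $-\Delta+U$ is positive on radial functions orthogonal to $\varphi$. For $p>1$ this is Lemma~\ref{lem:equiv}. For $p=1$ it is the classical positivity at a mass-subcritical ground state \cite{W86,K89}. Lemmas~\ref{lem:lim} and~\ref{lem:equiv} give $\Gamma(p_n,q_n)>0$ for large $n$.
\end{proof}

\appendix
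\section{The embedded spectrum}\label{app}

Fix any $\omega>0$ and drop it from the notation. We prove the following fact, which was used in Section~\ref{sec:res}.

\begin{proposition}\label{prop:emb}
Let $\tau>\omega$. If $\cL(\tau)(f,h)=0$, $h\in L^2$ and $\rho^{-1}\int_{|x|<\rho}|f|^2\to0$ as $\rho\to\infty$, then $f=h=0$.
\end{proposition}

The radial sector requires a sign property of the inhomogeneous equation.

\begin{lemma}\label{lem:h}
For $\rho\ge0$, the radial solution of $L^+\psi=-\phi$ with $\psi(\rho)=\psi'(\rho)=0$ is positive on $(\rho,\infty)$.
\end{lemma}

\begin{proof}
We have $L^+=L^--B$, where $B=(q-1)\phi^{q-1}-(p-1)\phi^{p-1}$. There is $r_B>0$ such that $B>0$ and $B'<0$ on $(0,r_B)$, and $B<0$ on $(r_B,\infty)$. Let $z$ be a solution of $L^+z=0$ on $(0,\infty)$ that decays and is positive at infinity. Put $\mu=r^{d-1}\phi^2$, $Z=z/\phi$ and $k=\psi/\phi$. Then
\[
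(\mu Z')'+B\mu Z=0,\qquad(\mu k')'+B\mu k=\mu.
\]

\emph{Step 1: the shape of $Z$.}
Since $\mu Z'=\int_r^\infty B\mu Z$, we have $Z>0$ and $Z'<0$ on $[r_B,\infty)$. If $Z'$ had no zero, then $z$ would be positive on $(0,\infty)$ and $L^+\ge0$, contrary to Lemma~\ref{lem:sign}. Let $r_1<r_B$ be the largest zero of $Z'$. Then $Z>0$ on $[r_1,\infty)$, and $Z'>0$ just to the left of $r_1$.

We claim that $Z'>0$ on $(0,r_1)$. Otherwise let $r_2\in(0,r_1)$ be the next zero of $Z'$. Then $\int_{r_2}^{r_1}B\mu Z=0$, so $Z$ changes sign exactly once in $(r_2,r_1)$. Let $\tilde Z(r)=Z(\max(r,r_2))$. Integrating by parts, we find that the form of $L^+$ vanishes at $\phi\tilde Z_+$, while its value at $\phi\tilde Z_-$ is a positive multiple of $-\int_0^{r_2}B\mu<0$. These two functions have disjoint supports. So the form is nonpositive on a plane in $H^1_\rad$, which contradicts Lemma~\ref{lem:sign}\,(iii).

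\emph{Step 2: positivity of $k$.}
We have
\[
K:=\mu(k'Z-kZ')=\int_\rho^r\mu Z\,ds.
\]
For $\rho=0$ this uses $k=O(r^2)$, $k'=O(r)$, $Z=O(r^{2-d})$ and $Z'=O(r^{1-d})$ at the origin. Suppose that $\rho<r_1$, and put $D=K+\mu Z'/B$ on $(\rho,r_1]$. Then $\liminf_{r\downarrow\rho}D\ge0$, and on $(\rho,r_1)$
\[
D'=\mu Z'\,(1/B)'>0,\qquad\Bigl(\frac{k'}{Z'}\Bigr)'=\frac{BD}{\mu Z'^2}.
\]
Thus $D>0$ on $(\rho,r_1]$, and $k'/Z'$ is increasing. Since $k'>0$ just to the right of $\rho$, we get $k>0$ on $(\rho,r_1]$. Also $K(r_1)=D(r_1)>0$.

Whether or not $\rho<r_1$, we now have $k\ge0$ and $K\ge0$ at the point $\max(\rho,r_1)$. Beyond that point $Z>0$, so $K>0$ and $(k/Z)'=K/(\mu Z^2)>0$. Hence $k>0$ there too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:emb}]
Suppose that the component of $(f,h)$ along some real spherical harmonic $Y$ of degree $\ell$ is nonzero, and denote its radial profile again by $(f,h)$. Put $\kappa=\sqrt{\tau+\omega}$. The pair $r^{(d-1)/2}(f,h)$ solves an integrable perturbation of a constant-coefficient system with characteristic roots $\pm i\sqrt{\tau-\omega}$ and $\pm\kappa$. By Levinson's theorem \cite[Chapter~3]{CL55} and the hypotheses on $f$ and $h$, it is a multiple of the solution with exponent $-\kappa$. After multiplying by a constant, the functions $w=h+f$ and $v=h-f$ are real, and both are asymptotic to $r^{-(d-1)/2}e^{-\kappa r}$. Their derivatives decay at the same rate, and
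\[
L^+(wY)=-\tau vY,\qquad L^-(vY)=-\tau wY.
\]

Let $\ell\ge1$, and let $(r_0,\infty)$ be the maximal interval on which $v,w>0$. Either $r_0=0$, or one of $v$, $w$ vanishes at $r_0$. We test the equation of that function (of $v$, if $r_0=0$) with its restriction to $\{|x|>r_0\}$. This gives an element of $H^1_\perp$ at which the form of $L^+$ or $L^-$ is negative, contrary to Lemma~\ref{lem:sign}.

Let $\ell=0$ and $\theta=v/\phi$. Then $\theta\to0$ at infinity, and
\[
r^{d-1}\phi^2\theta'=-\tau\int_r^\infty\phi w\,s^{d-1}\,ds.
\]
The integral is positive for large $r$ and vanishes at $r=0$. Let $\rho\ge0$ be its largest zero. On $(\rho,\infty)$ we have $\theta'<0$, and hence $v>0$. Let $\psi$ be as in Lemma~\ref{lem:h}. Both $\psi$ and $\psi'$ are $O(e^{\kappa'r})$ for every $\kappa'>\sqrt\omega$, while $\kappa>\sqrt\omega$. So Green's formula has no boundary terms, and
\[
0=\int_{|x|>\rho}\phi w=-\int_{|x|>\rho}w\,L^+\psi=-\int_{|x|>\rho}\psi\,L^+w=\tau\int_{|x|>\rho}\psi v>0.
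\]
This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A75} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975).
\bibitem{AH76} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. \textbf{30} (1976).
\bibitem{B13} D. Bambusi, \emph{Asymptotic stability of ground states in some Hamiltonian PDEs with symmetry}, Comm. Math. Phys. \textbf{320} (2013).
\bibitem{BLP81} H. Berestycki, P.-L. Lions and L. A. Peletier, \emph{An ODE approach to the existence of positive solutions for semilinear problems in $\R^N$}, Indiana Univ. Math. J. \textbf{30} (1981).
\bibitem{BP93} V. S. Buslaev and G. S. Perelman, \emph{Scattering for the nonlinear Schr\"odinger equation: states close to a soliton}, St. Petersburg Math. J. \textbf{4} (1993).
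\bibitem{C03} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CL55} E. A. Coddington and N. Levinson, \emph{Theory of ordinary differential equations}, McGraw-Hill, 1955.
\bibitem{CKSTT04} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004).
\bibitem{CGP25} C. Collot, P. Germain and E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, arXiv:2503.02957.
\bibitem{CHS12} O. Costin, M. Huang and W. Schlag, \emph{On the spectral properties of $L_\pm$ in three dimensions}, Nonlinearity \textbf{25} (2012).
\bibitem{C01} S. Cuccagna, \emph{Stabilization of solutions to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{54} (2001).
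\bibitem{C14} S. Cuccagna, \emph{On asymptotic stability of moving ground states of the nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{366} (2014).
\bibitem{CM21} S. Cuccagna and M. Maeda, \emph{A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II}, Discrete Contin. Dyn. Syst. Ser. S \textbf{14} (2021).
\bibitem{CM25} S. Cuccagna and M. Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, J. Funct. Anal. \textbf{288} (2025).
\bibitem{FH21} N. Fukaya and M. Hayashi, \emph{Instability of algebraic standing waves for nonlinear Schr\"odinger equations with double power nonlinearities}, Trans. Amer. Math. Soc. \textbf{374} (2021).
\bibitem{FH26} N. Fukaya and M. Hayashi, \emph{Instability theory of stationary solutions for nonlinear Schr\"odinger equations}, arXiv:2610.39830.
\bibitem{GSS87} M. Grillakis, J. Shatah and W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry I}, J. Funct. Anal. \textbf{74} (1987).
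\bibitem{GSS90} M. Grillakis, J. Shatah and W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry II}, J. Funct. Anal. \textbf{94} (1990).
\bibitem{JK79} A. Jensen and T. Kato, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions}, Duke Math. J. \textbf{46} (1979).
\bibitem{K26} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.
\bibitem{KMM17} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. \textbf{30} (2017).
\bibitem{K89} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989).
\bibitem{LY25} D. Li and K. Yang, \emph{The linearized cubic NLS has no embedded eigenvalue}, preprint, 2025.
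\bibitem{LN88} C.-S. Lin and W.-M. Ni, \emph{A counterexample to the nodal domain conjecture and a related semilinear equation}, Proc. Amer. Math. Soc. \textbf{102} (1988).
\bibitem{LS78} J. E. Lin and W. Strauss, \emph{Decay and scattering of solutions of a nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{30} (1978).
\bibitem{L84} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984).
\bibitem{M22} Y. Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. \textbf{3} (2022).
\bibitem{M24} Y. Martel, \emph{Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation}, Invent. Math. \textbf{237} (2024).
\bibitem{M93} K. McLeod, \emph{Uniqueness of positive radial solutions of $\Delta u+f(u)=0$ in $\R^n$, II}, Trans. Amer. Math. Soc. \textbf{339} (1993).
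\bibitem{PV99} B. Perthame and L. Vega, \emph{Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. \textbf{164} (1999).
\bibitem{S09} W. Schlag, \emph{Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation}, Ann. of Math. \textbf{169} (2009).
\bibitem{V09} N. Visciglia, \emph{On the decay of solutions to a class of defocusing NLS}, Math. Res. Lett. \textbf{16} (2009).
\bibitem{W86} M. I. Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. \textbf{39} (1986).
\end{thebibliography}
\end{document}
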